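\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{rw}{Related works}
\newtheorem*{mot}{Further questions}
\newtheorem*{plan}{Plan}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathrm{D}^b}
\newcommand{\Ku}{\mathsf{Ku}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
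\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title{Blow-ups of Fano threefolds of index two and the non-uniqueness of Kuznetsov components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be a Fano threefold of Picard rank one, index two and degree $d$. We prove that the blow-up of $Y$ at $d+1$ general points has an exceptional collection which is a basis of the numerical Grothendieck group. Its orthogonal complement takes the place of the Kuznetsov component: its Grothendieck group is the intermediate Jacobian of $Y$, and it has no stability conditions. When $Y$ is a cubic threefold, blowing up a single point already allows one to exchange $\Ku(Y)$ for a non-equivalent category without exceptional objects. For every smooth cubic fourfold, we show that after a blow-up the K3 category can be exchanged for a category which contains no K3 category.
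\end{abstract}

\section{Introduction}

Clemens and Griffiths proved in \cite{CG} that a smooth cubic threefold is not rational, by isolating the part of the intermediate Jacobian which blow-ups cannot change. Kuznetsov proposed to do the same with the derived category (see \cite{KuzCubic}, \cite{KuzRat}). One decomposes $\D(X)$ semiorthogonally as far as possible and discards the pieces which occur in varieties of dimension at most $\dim X-2$. What is left is called the Griffiths component. The model cases are cubic threefolds and cubic fourfolds, where it should be the Kuznetsov component.

This requires a form of the Jordan--H\"older property, which is known to fail in general by \cite{BBS}, \cite{KuzJH} and \cite{Krah}. The components responsible for these failures have Hochschild homology only in degree zero. So one could still hope that the component carrying the intermediate Jacobian of a cubic threefold, or the K3 Hodge structure of a cubic fourfold, is the same in every maximal decomposition of every birational model.

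The structure of these components makes the hope attractive. Let $Y$ be a Fano threefold with $\Pic(Y)=\Z H$ and $K_Y=-2H$, and let $d=H^3$. Then
$$\D(Y)=\langle \Ku(Y),\OO_Y,\OO_Y(H)\rangle,$$
and $\Ku(Y)$ has stability conditions by \cite{BLMS}. For a cubic threefold, $\Ku(Y)$ is fractional Calabi--Yau and determines $Y$ by \cite{BMMS}. Pertusi and Yang showed in \cite{PY} that its stability conditions are Serre-invariant and have smooth moduli spaces, and suggested regarding it as a non-commutative curve. This analogy is developed in \cite{LLPZ}, and Serre-invariant stability conditions are constructed for all Fano hypersurfaces in \cite{ALT}.

In this paper we show that the hope fails in both model cases. We write $\NN(-)$ for the numerical Grothendieck group and $J(Y)$ for the intermediate Jacobian. Our first result says that, after a blow-up, the whole numerical part of $\Ku(Y)$ can be replaced by exceptional objects.

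\begin{thm}\label{thm_main}
Let $Y$ be a smooth Fano threefold of Picard rank one, index two and degree $d$, and let $X$ be its blow-up at $d+1$ general points. Then there is a semiorthogonal decomposition
$$\D(X)=\langle \JJ,F_1,\dots,F_{2d+6}\rangle,$$
where the $F_i$ are exceptional sheaves whose classes form a basis of $\NN(X)$. The category $\JJ$ is non-zero and satisfies
$$\NN(\JJ)=0,\qquad K_0(\JJ)\cong J(Y),\qquad \HH_\bullet(\JJ)\cong H^3(Y,\C).$$
It has no stability conditions, and it has no admissible subcategory equivalent to $\Ku(Y)$ or to the derived category of a smooth projective variety.
\end{thm}

\noindent For comparison, Orlov's blow-up formula decomposes $\D(X)$ into $\Ku(Y)$ and only $2d+4$ exceptional objects.

With an arbitrary number of points, we obtain infinitely many replacements for $\Ku(Y)$ of the same size as $\Ku(Y)$.

\begin{thm}\label{thm_degree}
Let $Y$ be as above and let $X_n$ be its blow-up at $n\geq 0$ general points. Then $\D(X_n)$ has an exceptional collection of length $2n+2$ whose orthogonal complement $\cB_n$ has $\NN(\cB_n)\cong\Z^2$, with Euler form
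$$\begin{pmatrix}-1&0\\ 2-d+n&-1\end{pmatrix}.$$
Here $\cB_0=\Ku(Y)$, and infinitely many of the $\cB_n$ are pairwise non-equivalent. If $Y$ is a cubic threefold, then $\cB_1$ has no exceptional objects and no admissible subcategory equivalent to $\Ku(Y)$.
\end{thm}

\noindent Thus each point lowers the apparent degree by one. For a cubic threefold, $\cB_1$ has the Euler form of the Kuznetsov component of a quartic double solid.

Finally, we consider cubic fourfolds. By a \emph{K3 category} we mean an admissible subcategory with Serre functor $[2]$ and with the Hochschild homology of a K3 surface.

\begin{thm}\label{thm_fourfold}
Let $W$ be a smooth cubic fourfold. There is a smooth curve $Z\subset W$ with the following property. For every $m\geq1$, the derived category of the blow-up of $W$ along $Z$ and $m$ general points has a semiorthogonal decomposition into $3m+3$ exceptional objects, two copies of $\D(Z)$, and a category $\cK_m$ such that:
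\begin{enumerate}
\item[(i)] $\cK_m$ has the Hochschild homology of a K3 surface and has no exceptional objects;
\item[(ii)] no admissible subcategory of $\cK_m$ is a K3 category;
\item[(iii)] $\cK_m$ and $\cK_{m'}$ are not equivalent for $m\neq m'$.
\end{enumerate}
\end{thm}

\begin{rw}
The exceptional pairs in Lemma \ref{lemma_spherical} are the adherent pairs used by Kuznetsov and Shinder in \cite{KS} to absorb nodes. The idea of adding an exceptional object to a category and removing a different one goes back to Bondal's example in \cite{KuzJH}. Alexeev and Kuznetsov apply it to derived categories of curves in \cite{AK}, and their Brill--Noether modifications are the closest precedent we know for Theorems \ref{thm_degree} and \ref{thm_fourfold}. Decompositions of threefolds which are not related by mutations are constructed in \cite{Nor} and \cite{OY}.

Krah found in \cite{Krah} a non-full exceptional collection of maximal length on the blow-up of $\PP^2$ at ten general points; see \cite{MXY} for further rational surfaces. Theorem \ref{thm_main} is a statement of the same kind, and for $d=5$ the category $\JJ$ is a phantom. A blow-up of $\PP^2$ at ten points also appears in our proof, as the support of one of the sheaves $F_i$. We do not know an earlier exceptional collection of maximal length on a threefold with non-zero intermediate Jacobian.
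\end{rw}

\begin{mot}
Our results do not contradict the programs of \cite{HL} and \cite{KRZ}, which single out decompositions by means of quantum cohomology and stability conditions. They show that some such selection is needed even for cubic threefolds and fourfolds. We do not decide whether the Jordan--H\"older property holds for $\D(Y)$ itself, or whether $\Ku(Y)$ embeds in the derived category of every smooth projective birational model of a cubic threefold $Y$. We also do not prove that the new components are indecomposable; the statements above apply to all of their admissible subcategories, so this is not needed.
\end{mot}

\begin{plan}
Section 2 contains two ways of producing a new exceptional object from a given one. In Section 3 we find the rational curves on $Y$ which are used in the construction (Proposition \ref{prop_config}). In Section 4 we write down the exceptional collections and prove Theorems \ref{thm_main} and \ref{thm_degree}. Section 5 treats cubic fourfolds.
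\end{plan}

\section{Construction of exceptional objects}

In this section we fix the notation and prove two general lemmas. Varieties are smooth and projective over $\C$, and functors are derived.

\subsection{Semiorthogonal decompositions and their invariants}

A sequence $(F_1,\dots,F_r)$ in $\D(X)$ is an \emph{exceptional collection} if $\RHom(F_i,F_i)=\C$ and $\RHom(F_j,F_i)=0$ for $j>i$. For an admissible subcategory $\cA\subset\D(X)$, the group $\NN(\cA)$ is the quotient of $K_0(\cA)$ by the kernel of the Euler form $\chi$. It is free of finite rank.

The groups $K_0$, $\NN$ and $\HH_\bullet$ are additive in semiorthogonal decompositions, and $\HH_k(\D(X))=\bigoplus_{p-q=k}H^{p,q}(X)$ (see \cite{KuzHH}). The Euler form factors through the Chern character with values in $\HH_0$. Hence $\HH_0(\cA)=0$ implies $\NN(\cA)=0$.

As in \cite[Section 2]{PY}, the central charge of a stability condition on $\cA$ factors through a homomorphism from $K_0(\cA)$ to a lattice of finite rank, and it does not vanish on non-zero objects of the heart.

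Let $\pi\colon X\to X_0$ be the blow-up of a smooth subvariety $Z$ of codimension $c$. Let $j\colon E\to X$ be the exceptional divisor and $q\colon E\to Z$ the projection, and set $\OO_E(1)=\OO_E(-E)$. By \cite{Orl} we have
\begin{equation}\label{eq_orlov}
\D(X)=\langle\pi^*\D(X_0),\cD_0,\dots,\cD_{c-2}\rangle,\qquad \cD_k=j_*\big(q^*\D(Z)\otimes\OO_E(k)\big)\simeq\D(Z).
\end{equation}

\subsection{Modifying an exceptional object}

An object $K$ on a threefold $X$ is \emph{spherical} if $K\otimes\omega_X\cong K$ and $\RHom(K,K)=\C\oplus\C[-3]$. If $C\subset X$ is a smooth rational curve with normal bundle $\OO_C(-1)^{\oplus2}$, then every line bundle on $C$ is spherical (see \cite{ST}). The following lemma is known (see \cite{KS}); we include the proof.

\begin{lemma}\label{lemma_spherical}
Let $X$ be a threefold, let $F\in\D(X)$ be exceptional, and let $K$ be spherical with $\RHom(F,K)=\C$. Define $F'$ by the triangle $F'\to F\to K$, where the second arrow is non-zero. Then $(F',F)$ is an exceptional collection.
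\end{lemma}
\begin{proof}
The map $\RHom(F,F)\to\RHom(F,K)$ is an isomorphism, so $\RHom(F,F')=0$. The map $\RHom(K,K)\to\RHom(F,K)$ is surjective with kernel $\C[-3]$, so $\RHom(F',K)=\C[-2]$. Serre duality gives $\RHom(K,F')=\C[-1]$. Therefore $\RHom(F',F')=\RHom(K[-1],F')=\C$.
\end{proof}

The second construction works in any dimension.

\begin{lemma}\label{lemma_split}
Let $\cD=\langle\cA,M\rangle$ be an admissible subcategory of $\D(X)$, with $M$ exceptional, and let $i^!$ be the right adjoint of the inclusion of $\cA$. Assume that $i^!M\cong A\oplus B$ with $\RHom(A,B)=0$. Then the cone $M'$ of the induced morphism $A\to M$ is exceptional. Moreover, if we write $\cD=\langle M',\cA'\rangle$, then $\NN(\cA')$ is isomorphic to the group $\NN(\cA)$ endowed with the form
$$\chi'(x,y)=\chi(x,y)-\chi(x,A)\,\chi(y,B).$$
\end{lemma}
\begin{proof}
We have $i^!M'\cong B$, so $\RHom(A,M')=0$. Since $\RHom(M,A)=0$, it follows that
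$$\RHom(M',M')=\RHom(M,M')=\RHom(M,M)=\C.$$
The group $\NN(\cA')$ consists of the classes $z\in\NN(\cD)=\NN(\cA)\oplus\Z[M]$ with $\chi(z,M')=0$. These are the classes $\tilde x=x-\chi(x,B)[M]$ for $x\in\NN(\cA)$. Using $\chi(M,y)=0$ and $\chi(x,M)=\chi(x,A)+\chi(x,B)$, we obtain $\chi(\tilde x,\tilde y)=\chi'(x,y)$.
\end{proof}

\section{Rational curves on Fano threefolds of index $2$}

In this section we construct a configuration of rational curves through general points of $Y$, whose strict transforms will have normal bundle $\OO(-1)^{\oplus2}$.

\subsection{The linear system $|H|$}

Let $Y$ be a Fano threefold with $\Pic(Y)=\Z H$ and $K_Y=-2H$. We use the following facts (see \cite{IP}). The degree $d=H^3$ lies between $1$ and $5$. We have $H^\bullet(\OO_Y(H))=\C^{d+2}$ and $H^\bullet(\OO_Y(-H))=0$. A general member $S\in|H|$ is a smooth del Pezzo surface of degree $d$, with $\omega_S=\OO_S(-H)$. For $d\geq2$, the system $|H|$ defines a finite morphism $\varphi\colon Y\to\PP^{d+1}$. For $d=1$, it has one base point and defines a dominant rational map $\varphi\colon Y\dashrightarrow\PP^2$.

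A \emph{line} is a smooth rational curve $\ell$ with $H\cdot\ell=1$. A smooth rational curve is \emph{free} if its normal bundle is globally generated. The general member of a covering family of rational curves is free, and a general deformation of a free curve misses any given closed subset of codimension two (see \cite[II.3.11 and II.3.7]{Kol}).

\subsection{Balanced curves}

\begin{dfn}
A smooth rational curve $C\subset Y$ with $H\cdot C=k$ is \emph{balanced} if $N_{C/Y}\cong\OO_C(k-1)^{\oplus2}$. Equivalently, $H^\bullet(N_{C/Y}(-H))=0$.
\end{dfn}

General results on such curves can be found in \cite{Shen}. For what we need, there is a direct argument on a member of $|H|$.

\begin{lemma}\label{lemma_epsilon}
Let $S\in|H|$ be smooth. There is a homomorphism $\varepsilon\colon\Pic(S)\to\C$ such that a smooth rational curve $C\subset S$ is balanced if and only if $\varepsilon(C)\neq0$.
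\end{lemma}
\begin{proof}
The sequence $0\to T_S\to T_Y|_S\to\OO_S(H)\to0$ defines a class $e\in H^1(T_S\otimes\omega_S)=H^1(\Omega_S)$. After tensoring with $\omega_S$, the projection $T_S|_C\to N_{C/S}$ becomes the restriction map $\Omega_S|_C\to\omega_C$. Hence the sequence of normal bundles, twisted by $-H$, reads
$$0\to\omega_C\to N_{C/Y}(-H)\to\OO_C\to0,$$
and its class is $e|_C\in H^1(\omega_C)=\C$ up to sign. The middle term is acyclic exactly when this class is non-zero. We take $\varepsilon(L)=\int_S e\cup c_1(L)$.
\end{proof}

\begin{lemma}\label{lemma_line}
Some smooth member of $|H|$ contains a balanced line.
\end{lemma}
\begin{proof}
Every smooth member of $|H|$ contains lines, and all these lines form finitely many irreducible families. A free line is balanced, because its normal bundle has degree zero. So it is enough to show that one of the families covers $Y$.

Otherwise the lines lie in finitely many irreducible surfaces $R_j$. Let $S\in|H|$ be general and let $\ell\subset S\cap R_j$ be a line. If $\varphi(R_j)$ is a surface, then $S\cap R_j$ is an integral divisor on $S$ by Bertini's theorem. Thus $\ell$ is linearly equivalent on $S$ to a multiple of $H$, which contradicts $\ell^2=-1$. If $\varphi(R_j)$ is not a surface, then $d=1$ and $\varphi$ contracts $\ell$. Then $\ell$ is a component of a member of $|-K_S|$. This is impossible, since these members are integral of arithmetic genus one.
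\end{proof}

\begin{prop}\label{prop_curve}
There is a balanced curve $C\subset Y$ with $H\cdot C=d+1$ which lies in no member of $|H|$.
\end{prop}
\begin{proof}
Take $S$ as in Lemma \ref{lemma_line}, so that $\varepsilon\neq0$. Write $S$ as a blow-up of $\PP^2$, with line class $L$ and exceptional curves $e_1,\dots,e_{9-d}$. The class $\gamma=2L-e_1-\dots-e_{5-d}$ satisfies $H\cdot\gamma=d+1$ and $\gamma^2=d-1$. It contains a smooth rational curve. The same holds for its translates under the Weyl group, since they have the same expression for other blow-downs of $S$.

The Weyl group has type $E_8$, $E_7$, $E_6$, $D_5$ or $A_4$, so it acts irreducibly on $K_S^\perp\otimes\Q$. The class $\gamma$ is neither orthogonal nor proportional to $K_S$. Hence its orbit spans $\Pic(S)\otimes\Q$, and $\varepsilon$ does not vanish on the whole orbit. By Lemma \ref{lemma_epsilon} we get a balanced curve $C_0\subset S$ of degree $d+1$.

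The Hilbert scheme of $Y$ is smooth of dimension $2d+2$ at $C_0$. The surface $S$ is the only member of $|H|$ containing $C_0$, because two distinct members meet in a curve of degree $d$. The scheme of pairs $(C,S')$ with $C\subset S'\in|H|$ is proper over the Hilbert scheme, and its dimension at $(C_0,S)$ is at most
$$\dim|H|+h^0(N_{C_0/S})=(d+1)+d.$$
So a general deformation of $C_0$ lies in no member of $|H|$. It is balanced by semicontinuity.
\end{proof}

\subsection{Curves through general points}

\begin{prop}\label{prop_config}
Let $p_1,\dots,p_n\in Y$ be general points. Then there are pairwise disjoint balanced lines $\ell_i\ni p_i$. If $n=d+1$, they can be chosen so that the following also hold.
\begin{enumerate}
\item[(i)] There is a unique $S\in|H|$ through the points. It is smooth and contains none of the $\ell_i$.
\item[(ii)] There is a balanced curve $C\not\subset S$ of degree $d+1$ through the points, which meets each $\ell_i$ only at $p_i$ and is not tangent to it.
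\end{enumerate}
\end{prop}
\begin{proof}
The space of balanced curves of degree $k$ with $k$ distinct marked points is \'etale over $Y^k$, because the normal bundle twisted down by the points is acyclic. Let $\mathcal{L}\to Y$ be this space for $k=1$. It is non-empty by Lemma \ref{lemma_line}. Disjoint lines form a dense open subset of $\mathcal{L}^n$, since balanced lines are free. This proves the first claim.

Let $n=d+1$, and let $\mathcal{C}\to Y^n$ be the space of marked curves as in Proposition \ref{prop_curve}. The fibre product $\mathcal{P}=\mathcal{C}\times_{Y^n}\mathcal{L}^n$ is non-empty and \'etale over $Y^n$. It is enough to check that each condition holds on a dense open subset of $\mathcal{P}$.

General points impose independent conditions on $H^0(\OO_Y(H))$. Thus $S$ is unique, and it is a general member of $|H|$, hence smooth. Now fix a general $(\ell_i,p_i)\in\mathcal{L}$. The line $\ell_i$ misses the base locus of $|H|$, so $h^0(\II_{\ell_i}(H))=d$. Therefore no member of $|H|$ contains both $\ell_i$ and the other $d$ general points. This gives (i).

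On the blow-up of $Y$ at $p_i$, the strict transform of $C$ has normal bundle $\OO_C(d-1)^{\oplus2}$, so it is free. Its deformations correspond to the deformations of $C$ through $p_i$, and a general one misses the strict transform of $\ell_i$. This gives (ii).
\end{proof}

\section{Exceptional collections on the blow-ups}

In this section we apply Lemma \ref{lemma_spherical} to the curves of Proposition \ref{prop_config}, and then we prove Theorems \ref{thm_main} and \ref{thm_degree}.

\subsection{Exceptional divisors and lines}

Let $\pi\colon X=X_n\to Y$ be the blow-up at general points $p_1,\dots,p_n$, with exceptional divisors $E_i\cong\PP^2$. Set
$$h=\pi^*H-E_1-\dots-E_n,$$
so that $K_X=-2h$ and $\OO_X(h)|_{E_i}=\OO_{E_i}(1)$. Since $\pi_*\OO_X(-h)=\OO_Y(-H)$, we have $H^\bullet(\OO_X(-h))=0$.

From now on, $\ell_i$ denotes the strict transform of the line in Proposition \ref{prop_config}. It has normal bundle $\OO_{\ell_i}(-1)^{\oplus2}$, satisfies $h\cdot\ell_i=0$, and meets $E_i$ transversally in one point. The sets $E_i\cup\ell_i$ are pairwise disjoint. We put
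$$Q_i=\OO_{E_i}(-1),\qquad K_i=\OO_{\ell_i}(-1).$$
Grothendieck duality for $E_i\subset X$ gives
\begin{equation}\label{eq_Q}
\RHom(Q_i,F)=\mathrm{R}\Gamma(E_i,F|_{E_i})[-1]\quad\text{for every }F\in\D(X).
\end{equation}
Since $K_i$ is acyclic, Serre duality gives
\begin{equation}\label{eq_K}
\RHom(\OO_X(kh),K_i)=\RHom(K_i,\OO_X(kh))=0\quad\text{for every }k\in\Z.
\end{equation}

The sheaf $Q_i$ is exceptional, $K_i$ is spherical, and $\RHom(Q_i,K_i)=\C[-1]$ by \eqref{eq_Q}. Let $Q_i'$ be the non-split extension
$$0\to K_i\to Q_i'\to Q_i\to0.$$

\begin{prop}\label{prop_collection}
The sequence $\big(\OO_X(-h),\,Q_1',Q_1,\dots,Q_n',Q_n,\,\OO_X\big)$ is an exceptional collection.
\end{prop}
\begin{proof}
Each $(Q_i',Q_i)$ is an exceptional collection by Lemma \ref{lemma_spherical}, applied to $K_i[1]$. Different pairs have disjoint supports. The sheaves $Q_i$, $K_i$ and $\OO_X(-h)$ are acyclic, which gives the vanishing of morphisms from $\OO_X$. Finally, $\RHom(Q_i,\OO_X(-h))=0$ by \eqref{eq_Q} and $\RHom(K_i,\OO_X(-h))=0$ by \eqref{eq_K}.
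\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

Assume now that $n=d+1$. We denote by $S$ and $C$ the strict transforms of the surface and of the curve in Proposition \ref{prop_config}. They have the following properties.
\begin{itemize}
\item We have $H^\bullet(\OO_X(h))=\C$, and $S$ is the unique member of $|h|$. It is a smooth rational surface with $\omega_S=\OO_S(-h)$. It meets $E_i$ transversally along a $(-1)$-curve of $S$.
\item The curve $C$ has normal bundle $\OO_C(-1)^{\oplus2}$ and satisfies $h\cdot C=0$. It meets each $E_i$ transversally in one point, and it is disjoint from the $\ell_i$.
\item The surface $S$ is disjoint from $C$ and from the $\ell_i$, because these curves have $h$-degree zero and do not lie in $S$.
\end{itemize}

Write $\pi(S)$ as a blow-up of $\PP^2$, and let $\alpha\in\Pic(S)$ be the pullback of the difference of two exceptional curves. The pushforward of $\OO_S(\pm\alpha)$ to $\PP^2$ is the ideal sheaf of a point. Hence $H^\bullet(\OO_S(\pm\alpha))=0$. We set
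$$G=\omega_S(\alpha),$$
regarded as a sheaf on $X$.

\begin{prop}\label{prop_maximal}
The sequence
$$\big(G,\ \II_C,\ \OO_X(-h),\ Q_1',Q_1,\dots,Q_{d+1}',Q_{d+1},\ \OO_X\big)$$
is an exceptional collection of length $2d+6$. It is not full.
\end{prop}
\begin{proof}
By Proposition \ref{prop_collection}, we only need to consider the first two terms.

We begin with $\II_C$. Lemma \ref{lemma_spherical}, applied to $\OO_X\to\OO_C$, shows that $\II_C$ is exceptional and that $\RHom(\OO_X,\II_C)=0$. The restriction of $\II_C$ to $E_i$ is the ideal sheaf of a point in $\PP^2$, which is acyclic. So $\RHom(Q_i,\II_C)=0$ by \eqref{eq_Q}. As $C$ and $\ell_i$ are disjoint, $\RHom(K_i,\II_C)=0$ by \eqref{eq_K}. The equation of $S$ vanishes nowhere on $C$, so the restriction
$$\C=H^\bullet(\OO_X(h))\to H^\bullet(\OO_C(h))=\C$$
is an isomorphism. Thus $\RHom(\OO_X(-h),\II_C)=0$.

Next we consider $G$. The sequence $0\to\OO_X\to\OO_X(h)\to\OO_S(h)\to0$ shows that the normal bundle $\OO_S(h)$ is acyclic. Therefore $\RHom(G,G)=\mathrm{R}\Gamma(\OO_S)=\C$. We have $\RHom(\OO_X(-h),G)=\mathrm{R}\Gamma(\OO_S(\alpha))=0$. By Serre duality on $S$, the complex $\RHom(\OO_X,G)$ is dual to a shift of $\mathrm{R}\Gamma(\OO_S(-\alpha))=0$. Since $S$ is disjoint from $C$ and from $\ell_i$, we also get $\RHom(\II_C,G)=0$ and $\RHom(K_i,G)=0$. The restriction of $G$ to $E_i$ is a line bundle of degree $-1$ on the line $S\cap E_i$, so $\RHom(Q_i,G)=0$ by \eqref{eq_Q}. Hence the collection is exceptional.

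The same argument applies with $\omega_S(-\alpha)$ in place of $G$. If the collection were full, this sheaf would lie in $\langle G\rangle$, so it would be isomorphic to $G$. This is false, because $2\alpha\neq0$ in $\Pic(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\JJ\neq0$ be the right orthogonal of the collection in Proposition \ref{prop_maximal}. The threefold $X$ has Picard rank $d+2$ and $h^{p,0}(X)=0$ for $p>0$. Thus $\HH_0(\D(X))$ has dimension $2d+6$, and the remaining Hochschild homology is $H^3(X,\C)=H^3(Y,\C)$. By additivity, $\HH_0(\JJ)=0$ and $\HH_\bullet(\JJ)\cong H^3(Y,\C)$.

It follows that $\NN(\JJ)=0$, so the exceptional sheaves give a basis of $\NN(X)$. Every admissible subcategory of $\JJ$ also has trivial numerical Grothendieck group. This excludes $\Ku(Y)$ and the derived categories of varieties.

The group $K_0(\JJ)$ is now the kernel of $K_0(X)\to\NN(X)$. By \eqref{eq_orlov}, it is isomorphic to the kernel of $K_0(Y)\to\NN(Y)$. The filtration of $K_0(Y)$ by codimension has quotients $\Z$, $\Pic(Y)=\Z$, $\CH^2(Y)$ and $\CH^3(Y)=\Z$. By Riemann--Roch, a class is numerically trivial if and only if it is supported in codimension two, its $1$-cycle has degree zero, and its Euler characteristic vanishes. So the kernel is isomorphic to the group of $1$-cycles of degree zero modulo rational equivalence. These are the homologically trivial cycles, since $H^4(Y,\Z)\cong\Z$. As $\CH^3(Y)=\Z$, the Abel--Jacobi map identifies this group with $J(Y)$ by \cite[Theorem 1]{BS}.

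In particular $K_0(\JJ)$ is divisible, so every homomorphism from it to a lattice is zero. As $\JJ\neq0$, there are no stability conditions on $\JJ$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_degree}}

Let $n$ be arbitrary again. Since $\OO_X(h)=\OO_X(-h)\otimes\omega_X^{-1}$, Proposition \ref{prop_collection} and Serre duality give a semiorthogonal decomposition
$$\D(X)=\langle\cB_n,\,Q_1',Q_1,\dots,Q_n',Q_n,\,\OO_X,\OO_X(h)\rangle.$$
This defines $\cB_n$, and $\cB_0=\Ku(Y)$.

\begin{proof}[Proof of Theorem \ref{thm_degree}]
The group $\NN(X)$ has rank $2n+4$, so $\NN(\cB_n)$ has rank $2$. Let $\ell\subset X$ be the preimage of a line which misses the points $p_i$. Consider the classes
$$a=[\OO_X]-[\OO_\ell]-\sum_{i=1}^n[K_i],\qquad b=[\OO_\ell(-1)]-[\OO_X(-h)].$$
The Euler pairing of two sheaves supported on curves is zero. Moreover
$$\chi(\OO_X(kh),\OO_\ell(j))=j-k+1,\qquad\chi(\OO_\ell(j),\OO_X(kh))=k-j+1,$$
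and $\chi(\OO_X(kh))$ equals $-1$, $0$, $1$, $d+2-n$ for $k=-2,-1,0,1$ respectively.

These formulas, together with \eqref{eq_Q} and \eqref{eq_K}, give $\chi(F,a)=\chi(F,b)=0$ when $F$ is one of $Q_i$, $K_i$, $\OO_X$, $\OO_X(h)$. Hence $a,b\in\NN(\cB_n)$. They also give
$$\chi(a,a)=\chi(b,b)=-1,\qquad\chi(a,b)=0,\qquad\chi(b,a)=2-d+n.$$
The determinant of this matrix is $1$, so $a,b$ is a basis.

The number $|\chi(a,b)-\chi(b,a)|=|2-d+n|$ does not depend on the basis. Thus infinitely many $\cB_n$ are pairwise non-equivalent. If $d=3$, the Euler form of $\cB_1$ is negative definite, so $\cB_1$ has no exceptional objects. It is also symmetric, while the Euler form of $\Ku(Y)=\cB_0$ is not. So $\Ku(Y)$ does not embed in $\cB_1$.
\end{proof}

As a consequence, passing to finer decompositions does not restore uniqueness.

\begin{cor}
Assume $d\leq4$ and let $X$ be as in Theorem \ref{thm_main}. No refinement of the decomposition in Theorem \ref{thm_main} has the same components, up to order and equivalence, as a refinement of Orlov's decomposition of $\D(X)$ into $\Ku(Y)$ and exceptional objects.
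\end{cor}
\begin{proof}
For $d\leq4$ we have $\chi(x,x)\leq0$ on $\NN(\Ku(Y))$. So every refinement of Orlov's decomposition has a component $\cA$ without exceptional objects and with $\NN(\cA)\neq0$. In a refinement of the other decomposition, each component is generated by an exceptional object or has $\NN=0$.
\end{proof}

\section{Cubic fourfolds}

Let $W\subset\PP^5$ be a smooth cubic fourfold. Its Kuznetsov component $\Ku(W)=\langle\OO_W,\OO_W(1),\OO_W(2)\rangle^\perp$ is a K3 category by \cite{KuzCubic}, and its Euler form is symmetric and even (see \cite{AT}). In this section we apply Lemma \ref{lemma_split} to a line bundle on a blow-up of $W$.

By Serre duality,
$$\D(W)=\langle\OO_W(-2),\OO_W(-1),\Ku(W),\OO_W\rangle=\langle\OO_W(-3),\OO_W(-2),\OO_W(-1),\Ku(W)\rangle.$$
In particular, the right adjoint $i^!$ of the inclusion of $\Ku(W)$ kills $\OO_W(-k)$ for $k=1,2,3$.

\subsection{A curve whose ideal projects to a torsion sheaf}

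Let $Y\subset W$ be a smooth hyperplane section. Every smooth cubic threefold is Pfaffian (see \cite[Section 8]{Beau}). This means that there is a bundle $U$ of rank $2$ on $Y$ with a resolution
$$0\to\OO_{\PP^4}(-2)^{\oplus6}\to\OO_{\PP^4}(-1)^{\oplus6}\to U\to0.$$
Its Chern character on $Y$ is $2\ch(\II_{\ell/Y})$, where $\ell$ is a line. The resolution shows that $U$, $U(-1)$ and $U(-2)$ are acyclic. Hence $U$, regarded as a sheaf on $W$, lies in $\Ku(W)$.

The number $\chi_W(x,U)$ is even for every class $x$. Since $\chi_Y(\II_{\ell/Y},\II_{\ell/Y}(t))=\chi(\OO_Y(t))-2(t+1)$, we also have
\begin{equation}\label{eq_UU}
\chi_W(U,U)=\chi_Y(U,U)-\chi_Y(U,U(1))=-4-4=-8.
\end{equation}

\begin{lemma}\label{lemma_Z}
There is a smooth curve $Z\subset Y$ such that $i^!\II_{Z/W}\cong U[-1]$.
\end{lemma}
\begin{proof}
Let $V$ be the kernel of $\OO_Y(-1)^{\oplus6}\to U$. It is a bundle of rank $4$ with determinant $\OO_Y(-6)$, and $V(2)$ is globally generated. Three general sections of $V(2)$ degenerate along a smooth subscheme $Z$ of codimension two, and give an exact sequence
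$$0\to\OO_Y(-2)^{\oplus3}\to V\to\II_{Z/Y}\to0.$$
As $V$ is acyclic, $H^0(\II_{Z/Y})=H^1(\II_{Z/Y})=0$. So $Z$ is non-empty and connected. The functor $i^!$ kills $\OO_W(-1)$, $\OO_Y(-1)$ and $\OO_Y(-2)$. Therefore
$$i^!\II_{Z/W}\cong i^!\II_{Z/Y}\cong i^!V\cong U[-1].\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm_fourfold}}

Let $P$ be a set of $m$ points of $W\setminus Y$. Let $\pi\colon X\to W$ be the blow-up along $Z\sqcup P$, let $E$ be the total exceptional divisor, and set $M=\OO_X(-E)$. We identify $\D(W)$ with its image under $\pi^*$.

\begin{lemma}\label{lemma_M}
The category $\cD=\langle\Ku(W),M\rangle$ is a component of a semiorthogonal decomposition of $\D(X)$ whose other components are two copies of $\D(Z)$ and $3m+2$ exceptional objects. It satisfies the assumptions of Lemma \ref{lemma_split}, with $A=U[-1]$ and $B=i^!\OO_P[-1]$.
\end{lemma}
\begin{proof}
By \eqref{eq_orlov} we have
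$$\D(X)=\langle\OO_W(-2),\OO_W(-1),\Ku(W),\OO_X,\cD_0,\cD_1,\cD_2\rangle,$$
where $\cD_0\simeq\cD_1\simeq\D(Z\sqcup P)$ and $\cD_2\simeq\D(P)$. The cone of $M\to\OO_X$ is $\OO_E\in\cD_0$. Moreover $\RHom(M,\cD_0)=0$, because $\OO_E(-1)$ has no cohomology along the fibres of $q$. Hence $\langle\OO_X,\cD_0\rangle=\langle\cD_0,M\rangle$. Mutating $\cD_0$ to the right of $M$ proves the first claim.

The right projection of $M$ to $\Ku(W)$ is $i^!\pi_*M=i^!\II_{(Z\sqcup P)/W}$. By Lemma \ref{lemma_Z}, it fits in a triangle
$$i^!\pi_*M\to U[-1]\to i^!\OO_P.$$
We have $\RHom(U,i^!\OO_P)=\RHom(U,\OO_P)=0$, since $U$ is supported on $Y$. So the triangle splits, and $\RHom(A,B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fourfold}]
By Lemmas \ref{lemma_split} and \ref{lemma_M}, we can write $\cD=\langle M',\cK_m\rangle$ with $M'$ exceptional. This gives the required decomposition of $\D(X)$, and $\HH_\bullet(\cK_m)\cong\HH_\bullet(\Ku(W))$ by additivity.

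Since $\chi(y,i^!\OO_P)=m\rk(y)$, the group $\NN(\cK_m)$ is $\NN(\Ku(W))$ endowed with the form
$$\chi_m(x,y)=\chi(x,y)-m\,\chi(x,U)\rk(y).$$
The number $\chi_m(x,x)$ is always even, so $\cK_m$ has no exceptional objects. This proves (i).

The kernel $R$ of $\OO_W^{\oplus6}\to U(1)$ has rank $6$ and lies in $\Ku(W)$. By \eqref{eq_UU},
$$\chi_m(U,R)-\chi_m(R,U)=48m\neq0.$$
Thus the antisymmetric part of $\chi_m$ is $m$ times a fixed non-zero form. The greatest common divisor of its values is an invariant of $\cK_m$, and this proves (iii).

Finally, assume that $\cA\subset\cK_m$ is an admissible K3 category. Its orthogonal in $\cK_m$ has zero Hochschild homology, hence trivial numerical Grothendieck group. So $\NN(\cA)=\NN(\cK_m)$. The Serre functor of $\cA$ is $[2]$, so its Euler form is symmetric, while $\chi_m$ is not. This contradiction proves (ii).
\end{proof}

\end{document}
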